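# A dichotomy for counting homomorphisms modulo 2 to any finite structure

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that, for every finite relational structure $H$, counting homomorphisms to $H$ modulo 2 is either solvable in polynomial time or $\oplus\mathrm P$-complete. The criterion is explicit and decidable. Mark the subsets $\{x_1=x_2\}$ and $\{x_2=x_3\}$ of $H^3$, and repeatedly pass to the fixed points of an involution. The problem is in the polynomial-time case exactly when only diagonal elements survive. Such a dichotomy was previously known for undirected graphs, for domains of size at most three, and for conservative structures.

## 1. Introduction

For a fixed finite relational structure $H$, the problem $\oplus\mathrm{CSP}(H)$ asks for the parity of $\hom(I,H)$, the number of homomorphisms from an input structure $I$ to $H$.

**Previous results.** The decision version of this problem is classified for all $H$ [Bul17, Zhu20], and so is the exact counting version [Bul13, DR13]. The parity version has been classified in the following cases.

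- Faben [Fab08] settled two-element domains.
- Faben and Jerrum [FJ15] conjectured a dichotomy for undirected graphs and proved it for trees. Göbel, Goldberg and Richerby proved it for cactus graphs [GGR14] and square-free graphs [GGR16]. Focke, Goldberg, Roth and Živný proved it for $K_4$-minor-free graphs [FGRZ21]. Bulatov and Kazeminia [BK22] proved it for all undirected graphs, and for every prime modulus.
- Kazeminia and Bulatov [KB25] began the study of arbitrary structures and showed that key ingredients of the graph case fail already for digraphs. They then classified $\oplus\mathrm{CSP}(H)$ for three-element structures and for 2-conservative structures, in which every unary relation is definable using parity quantifiers [BK26].

**The new result.** An *involution* is an automorphism of order 2. Given a structure, replace it by the substructure induced on the fixed points of an involution, and repeat until no involution remains. The outcome is its *reduction*. It may be empty, and it is unique up to isomorphism.

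Let $H^{[3]}$ be the direct power $H^3$ with two extra unary relations,
$$D_{12}=\{(x_1,x_2,x_3):x_1=x_2\},\qquad D_{23}=\{(x_1,x_2,x_3):x_2=x_3\}.$$
We say that $H$ satisfies the **cube condition** if the reduction of $H^{[3]}$ is contained in the diagonal $D_{12}\cap D_{23}$.

**Theorem 1.** *Let $H$ be a finite relational structure. If $H$ satisfies the cube condition, then $\oplus\mathrm{CSP}(H)$ is solvable in polynomial time. Otherwise it is $\oplus\mathrm P$-complete under polynomial-time Turing reductions.*

The theorem is new even for digraphs. Testing the cube condition is in NP, since a sequence of involutions certifies it.

**Example.** Let $H$ have domain $\{(b,c):b,c\in\mathbb F_2\}$, all four singleton unary relations, and one ternary relation. The ternary relation says that exactly one of the three $b$'s is 1 and that the three $c$'s sum to 0. This structure has no nontrivial automorphism, and its decision problem is NP-complete.

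Write a point of $H^3$ as $((b_j,c_j))_{j=1}^3$. Adding $b_1+b_2$ to every $c_j$ is an involution of $H^{[3]}$. The same holds for $b_2+b_3$, $c_1+c_2$ and $c_2+c_3$. Using these four involutions in turn leaves the diagonal, so $\oplus\mathrm{CSP}(H)$ is tractable.

**Method.** We regard the solution set of an instance as a set with equivalence relations, one for each variable. Section 3 shows that every such object with at least two points contains an irreducible *local direct factor*. Section 4 uses this factor to prove hardness whenever the object has no involution. Section 5 gives an algorithm for all remaining cases.

Obtaining gadgets nonconstructively from Lovász's counting argument and automorphisms of powers follows [BK22]; see also [DR13]. Finding symmetries of an instance by solving a CSP over a group follows [BK26]. The maximum argument in Lemma 8 adapts Friedman's argument for road colouring [Fri90].

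## 2. Preliminaries and outline

Structures and signatures are finite, and relations have positive arity. In the next lemma, structures may also have constants, which homomorphisms must respect. The lemma is standard [Lov67, FJ15].

**Lemma 2.**

1. *Passing to the fixed points of an involution of $A$ preserves $\hom(G,A)$ modulo 2.*
2. *If $\hom(G,A)=\hom(G,A')$ for all $G$, then $A\cong A'$. If $A$ and $A'$ are involution-free, congruence modulo 2 suffices.*
3. *If $A$ is involution-free, then $\hom(G,A)$ is odd for some quotient $G$ of $A$.*

*Proof.* An involution pairs up the homomorphisms whose image it does not fix pointwise. This proves part 1.

By inclusion–exclusion, the number of injective homomorphisms is
$$\operatorname{inj}(G,A)=\sum_E(-1)^{|E|}\hom(G/E,A),$$
where $E$ ranges over sets of pairs of distinct elements, and $G/E$ identifies each pair in $E$. The number $\operatorname{inj}(A,A)=|\operatorname{Aut}A|$ is positive, and it is odd if $A$ is involution-free. This proves part 3. Under either hypothesis of part 2, it also gives injective homomorphisms $A\to A'$ and $A'\to A$, so $A\cong A'$. ∎

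In particular, reductions are unique up to isomorphism.

**Lemma 3.** *$H$ satisfies the cube condition if and only if, for every instance $I$ and all $U,V\subseteq I$,*
$$\#\{(h_1,h_2,h_3)\in\operatorname{Hom}(I,H)^3:\ h_1|_U=h_2|_U,\ h_2|_V=h_3|_V\}\equiv\hom(I,H)\pmod 2.\tag{1}$$

*Proof.* The left side counts homomorphisms from $(I,U,V)$ to $H^{[3]}$. The right side counts those into the diagonal. If (1) always holds, these two structures have isomorphic reductions, which gives the cube condition. Conversely, the cube condition makes the parity of the left side independent of $U$ and $V$. Taking $U=V=I$ gives (1). ∎

The left side of (1) also counts homomorphisms to $H$ from three glued copies of $I$. Hence the cube condition passes from a structure to its reduction.

A **space** is a nonempty finite set with a finite indexed family of equivalence relations $\theta_i$. Products and nonempty subsets of spaces are spaces. We often use that constant maps between spaces are homomorphisms, and that bijective endomorphisms are automorphisms.

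For an instance $I$ of $H$, let $X_I=\operatorname{Hom}(I,H)$. For each variable $v$, put $h\mathrel{\theta_v}h'$ if $h(v)=h'(v)$. Then $X_I$ is a space or is empty.

We prove the following two theorems.

**Theorem 4.** *If $X$ is an involution-free space with at least two points, then $\oplus\mathrm{CSP}(X)$ is $\oplus\mathrm P$-hard and $X$ fails the cube condition.*

**Theorem 5.** *Suppose that, for every instance $I$ of $H$ and every nonempty structure $J$ in the signature of $X_I$,*
$$\hom(J,X_I)\equiv|X_I|\pmod2.\tag{2}$$
*Then $\oplus\mathrm{CSP}(H)$ is solvable in polynomial time.*

*Proof of Theorem 1.* Given $I$ and $J$, take one copy of $I$ for each vertex of $J$. Along each $\theta_v$-edge of $J$, identify the two copies of $v$. The resulting instance $I[J]$ satisfies
$$\operatorname{Hom}(I[J],H)=\operatorname{Hom}(J,X_I).$$
Thus $\oplus\mathrm{CSP}(X_I)$ reduces to $\oplus\mathrm{CSP}(H)$. Also, (1) for $H$ implies (1) for $X_I$, by taking $U$ and $V$ to be unions of copies of $I$.

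Suppose the reduction of some $X_I$ has at least two points. Theorem 4 then shows that $H$ fails the cube condition and that $\oplus\mathrm{CSP}(H)$ is $\oplus\mathrm P$-hard. Membership in $\oplus\mathrm P$ is immediate.

Otherwise every $X_I$ reduces to one point or to the empty structure, so (2) holds. Theorem 5 gives an algorithm. Identity (1) is a case of (2) in which $J$ has three vertices, so $H$ satisfies the cube condition. ∎

## 3. Local factors

All counting in Sections 3.1 and 3.2 is exact.

A *gadget* is a structure $J$ in the signature of a space $X$, together with a tuple of roots, not necessarily distinct. Let $S_X(\bar x)$ be the set of homomorphisms $J\to X$ sending the roots to $\bar x$. Call $\bar x$ *feasible* if this set is nonempty.

For any equivalence relation $\tau$ on $X$, the *$\tau$-pattern* of a homomorphism is the induced map $J\to X/\tau$. Let $P^\tau_{\bar x}$ be the distribution of the $\tau$-pattern of a uniformly random element of $S_X(\bar x)$.

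### 3.1 Tight and free equivalences

An equivalence $\rho\subseteq\tau$ is *$\tau$-invisible* if, in every gadget, $P^\tau_{\bar x}=P^\tau_{\bar y}$ whenever $\bar x,\bar y$ are feasible and coordinatewise $\rho$-related. An equivalence $\mu$ is **free** if it is $\mu$-invisible. The full relation is free.

A *$\tau$-mixer* is an automorphism $\pi=(\pi_X,\pi_C)$ of $X\times C$, for some space $C$, such that $\pi_X(x,c)\mathrel\tau x$ for all $x,c$. Its *slices* are the endomorphisms $\pi_X(\cdot,c)$ of $X$. Call $\tau$ **tight** if all slices of all $\tau$-mixers are bijective.

The inverse of a mixer is a mixer. Mixers on $X\times C$ and $X\times C'$ can be applied in succession on $X\times C\times C'$. Hence the slices of $\tau$-mixers form a finite monoid.

**Lemma 6.** *Let $\rho$ be $\tau$-invisible. Then $X^2$ has an automorphism $s$ that preserves $T\times T'$ for all $\tau$-classes $T,T'$, and satisfies $s(x,y)=(y,x)$ whenever $x\mathrel\rho y$. If $\tau$ is tight, then $\rho$ is equality.*

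*Proof.* Add the sets $T\times T'$ to $X^2$ as unary relations. Add one constant for each $(x,y)\in\rho$, interpreted as $(x,y)$ in one structure and as $(y,x)$ in another. Let $\bar x$ and $\bar y$ list the first and second entries of these pairs.

Homomorphisms from a test structure to the first structure are the pairs in $S_X(\bar x)\times S_X(\bar y)$ whose $\tau$-patterns satisfy the unary constraints. For the second structure, $\bar x$ and $\bar y$ are interchanged. The two counts are equal by invisibility, both being zero if either tuple is infeasible. Lemma 2 gives $s$.

The map $s$ is a $\tau$-mixer. If $x\mathrel\rho y$, its slice $s_1(\cdot,y)$ sends both $x$ and $y$ to $y$. Tightness therefore forces $x=y$. ∎

**Lemma 7.** *Let $\tau$ be tight.*

1. *If an endomorphism $e$ satisfies $P^\tau_{\bar x}=P^\tau_{e\bar x}$ for every gadget and every feasible $\bar x$, then $e$ is bijective.*
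2. *If $\pi$ is a $\tau$-mixer on $X\times C$ and $u:X\to C$ is a homomorphism, then $e(x)=\pi_X(x,u(x))$ is bijective.*

*Proof.* In part 1, the one-vertex gadget shows that $\ker e\subseteq\tau$. The hypothesis then makes $\ker e$ $\tau$-invisible, and Lemma 6 applies.

In part 2, $\pi$ maps the nonempty set $S_X(\bar x)\times S_C(u\bar x)$ bijectively onto a set $S_X(e\bar x)\times S_C(\bar c)$. It preserves the $\tau$-pattern of the first component, so part 1 applies. ∎

**Lemma 8.** *If $\tau$ is not tight, then it contains a free equivalence other than equality.*

*Proof.* Choose a slice $e$ with smallest image. Passing to a power, assume $e^2=e$. Put $\mu=\ker e$. Then $\mu\subseteq\tau$, and $\mu$ is not equality. By minimality, $\ker(e'e)=\mu$ for every slice $e'$. We show that $\mu$ is free.

Fix a gadget $J$. A *move* is a self-map $h\mapsto\pi_X(h,g)$ of $\operatorname{Hom}(J,X)$, where $\pi$ is a $\tau$-mixer on some $X\times C$ and $g\in\operatorname{Hom}(J,C)$. Moves are closed under composition, and $h\mapsto eh$ is a move. A move acts at each vertex by a slice. Hence, for every move $w$,
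$$weh=weh'\iff eh=eh'.\tag{3}$$
If a move sends $h$ to $h'$, the inverse mixer supplies a move sending $h'$ to $h$. Thus reachability by moves is an equivalence relation. Fix one of its classes, $\Omega$.

For a homomorphism $h$ from $J$ to any space, let $S_h$ be the set of homomorphisms to that space agreeing with $h$ on the roots. For $h\in\Omega$ and a move $w$, define
$$\phi(h,w)=\Pr_{h'\in S_h}[wh'=wh].$$
Let $(h_0,w_0)$ attain the maximum value $\phi_0$. We claim that $\phi(h,e)=\phi_0$ for every $h\in\Omega$.

Choose a move $u$ with $ueh=h_0$, and write $ue=\pi_X(\cdot,g)$. The automorphism $\pi$ maps $S_h\times S_g$ bijectively onto $S_{h_0}\times S_{g_0}$, where $(h_0,g_0)=\pi(h,g)$. Therefore
$$\phi_0=\mathop{\mathbb E}_{g'\in S_g}\ \Pr_{h'\in S_h}\big[w_0\pi_X(h',g')=w_0h_0\big].$$
If the event for a given $g'$ contains some $h''$, then $h''\in\Omega$, and its probability is $\phi(h'',w_0\pi_X(\cdot,g'))\le\phi_0$. So every term of the average equals $\phi_0$. The term $g'=g$ is $\phi(h,w_0ue)$, which equals $\phi(h,e)$ by (3). This proves the claim.

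In particular, $\phi(h,e)=\phi(eh,e)$ for every $h$. The maps $h$ and $eh$ have the same $\mu$-pattern. If $h$ has root values $\bar x$, the equality says that $P^\mu_{\bar x}$ and $P^\mu_{e\bar x}$ give this pattern the same probability. The two distributions thus agree on the support of the first, so they are equal. Since $\mu$-related tuples have the same image under $e$, the equivalence $\mu$ is free. ∎

### 3.2 Irreducible local factors

A space $B$ with $|B|\ge2$ is a **local factor** of $X$ if some subspace $Y\subseteq X$ has the following properties.

- $Y\cong B\times C$ for a space $C$.
- $Y$ is a union of $\theta_i$-classes of $X$ for every $i$ such that $\theta_i$ is not full on $B$.

We call these indices $i$ *active*.

A local factor of a local factor is a local factor. Indeed, if $B'\times C'\subseteq B$ witnesses that $B'$ is a local factor of $B$, use $B'\times C'\times C\subseteq Y$. Every index active for $B'$ is active for $B$.

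**Lemma 9.** *Let $\mu$ be minimal among the free equivalences on $X$ other than equality. Then every non-singleton $\mu$-class is a local factor of $X$.*

*Proof.* Take $s$ from Lemma 6 with $\rho=\tau=\mu$, and let $d=s_1$. Then $d:X^2\to X$ is a homomorphism, $d(x,y)\mathrel\mu x$ always, and $d(x,y)=y$ if $x\mathrel\mu y$. Fix a non-singleton class $B$ and a point $z\in B$. The homomorphism $f=d(z,\cdot):X\to B$ is the identity on $B$.

*We claim that $f$ is injective on each $\mu$-class.* Obtain $\tau$ from $\mu$ by splitting $B$ into singletons. By Lemma 8 and minimality, $\tau$ is tight. By Lemma 6, it suffices to show that $\rho=\mu\cap\ker f\subseteq\tau$ is $\tau$-invisible.

Let $\bar x,\bar y$ be feasible and $\rho$-related in a gadget $J$. Their $\mu$-patterns have the same distribution. Fix a $\mu$-pattern $p$ of positive probability. It remains to compare the conditional distributions of the values on $p^{-1}(B)$.

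Let $S_X(\bar x;p)$ consist of the elements of $S_X(\bar x)$ with pattern $p$, and let $\bar z=(z,\dots,z)$. Applying $s$ gives a bijection of nonempty sets
$$S_B(\bar z)\times S_X(\bar x;p)\longrightarrow S_B(f\bar x)\times S_X(s_2(\bar z,\bar x);p).$$
On $p^{-1}(B)$, this bijection swaps the two components. So the conditional distribution for $\bar x$ is that of the restriction of a uniform element of $S_B(f\bar x)$. Since $f\bar x=f\bar y$, the claim follows.

The choice of $B$ was arbitrary, so all non-singleton classes have the same size, and $f$ maps each bijectively onto $B$. Let $Y$ be their union and $C=Y\cap f^{-1}(z)$. Each of these classes contains exactly one point of $C$. We identify $Y$ with $B\times C$ by sending $x$ to $f(x)$ together with the point of $C$ in its class.

Suppose that non-singleton classes $E,E'$ contain points $x\in E$ and $x'\in E'$ with $x\mathrel{\theta_i}x'$. Then $f\times f$ injects $\theta_i\cap(E\times E')$ into $\theta_i\cap B^2$. By the claim applied to $E$ and $E'$, the map $d(x,\cdot)\times d(x',\cdot)$ is an injection in the other direction. So both are bijections. For $u\in E$ and $u'\in E'$, we therefore have
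$$u\mathrel{\theta_i}u'\iff f(u)\mathrel{\theta_i}f(u').$$
In particular, the points of $C$ in $E$ and $E'$ are $\theta_i$-related. It follows that $Y\cong B\times C$ as spaces.

Finally, suppose $x\in Y$, $x'\notin Y$ and $x\mathrel{\theta_i}x'$. For every $u\mathrel\mu x$,
$$u=d(x,u)\mathrel{\theta_i}d(x',u)=x'.$$
So $\theta_i$ is full on the class of $x$, and hence on $B$. Thus $i$ is not active. ∎

Call a space with at least two points **irreducible** if every equivalence on it other than the full relation is tight.

**Proposition 10.** *Every space with at least two points has an irreducible local factor.*

*Proof.* The full relation is free, so Lemma 9 gives a local factor. Choose one, $B$, of least size. If some non-full equivalence on $B$ were not tight, Lemmas 8 and 9 would give a smaller local factor of $B$, and hence of the original space. ∎

### 3.3 Irreducible spaces without involutions

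A *pp-formula* is built from the $\theta_i$ and equality using conjunction and existential quantification. A pp-formula $\varphi(x,\bar y,\bar z)$ defines on any space $A$ a matrix
$$M^A_\varphi(x,\bar y)=\#\{\bar z:A\models\varphi(x,\bar y,\bar z)\}.$$
Constant assignments satisfy $\varphi$, so no row is zero. The *overlap graph* joins two rows if some column is nonzero in both. Call $A$ **linked** if some $M^A_\varphi$ has connected overlap graph and real rank greater than one.

**Lemma 11.** *An irreducible space $B$ that is not linked has an involution.*

*Proof.* Let $\tau$ be maximal among the pp-definable equivalences on $B$ other than the full relation.

Suppose the rows of $M^B_\varphi$ depend only on the $\tau$-class of $x$. The components of its overlap graph form a pp-definable equivalence containing $\tau$, which must be $\tau$ or the full relation. Since $B$ is not linked, we obtain:

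$(\ast)$ *Either each column is supported within one $\tau$-class, or the matrix has rank one.*

*Step 1: every endomorphism $e$ with $e(x)\mathrel\tau x$ for all $x$ is bijective.*

Take a gadget with vertices $v_1,\dots,v_n$, a feasible tuple $\bar x$, and $h\in S_B(\bar x)$. For $j\le n$, consider the matrix with entries
$$M\big(x;\bar x',y_1,\dots,y_{j-1}\big)=\#\{g\in S_B(\bar x'):\ g(v_l)\mathrel\tau y_l\ (l<j),\ g(v_j)\mathrel\tau x\}.$$
Property $(\ast)$ applies to it. Take $y_l=h(v_l)$, and compare the columns with $\bar x'=\bar x$ and $\bar x'=e\bar x$. Both are nonzero in row $h(v_j)$, as witnessed by $h$ and $eh$. In either case of $(\ast)$, they are proportional.

These columns determine the conditional distributions of the class of $v_j$, given the classes of the earlier vertices. Multiplying over $j$ shows that $P^\tau_{\bar x}$ and $P^\tau_{e\bar x}$ agree on the pattern of $h$. As $h$ was arbitrary, the distributions are equal. Since $\tau$ is tight, Lemma 7 applies.

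*Step 2: some endomorphism induces a permutation of order 2 on $Q=B/\tau$.*

Endomorphisms preserve $\tau$. Let $E\subseteq Q^Q$ be the set of maps they induce, regarded as a $|Q|$-ary relation on $Q$. Its preimage on $B$ is pp-definable, by quantifying over the values of an endomorphism.

Take a nonempty instance $G$ of $(Q;E)$ and order its variables. The projection of its solution set onto the first $j$ variables has a pp-definable preimage on $B$. Apply $(\ast)$ to this relation, with the $j$th variable indexing rows and with $\bar z$ empty. Either every prefix of length $j-1$ of a solution extends to exactly one such prefix of length $j$, or every one extends to exactly $|Q|$. For $j=1$ the latter holds, because $E$ contains the constant tuples.

Thus $\hom(G,(Q;E))=|Q|^a$ for some $a\ge1$. Modulo 2, these counts are those of a one-point structure if $|Q|$ is odd, and those of the empty structure if $|Q|$ is even. As $|Q|\ge2$, Lemma 2 shows that $(Q;E)$ has an involution $g$. Since $\mathrm{id}\in E$, also $g=g\circ\mathrm{id}\in E$.

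Let $e$ be an endomorphism inducing $g$. By Step 1, $e^2$ is bijective. So $e$ is an automorphism of even order, and a power of it is an involution. ∎

## 4. Hardness: proof of Theorem 4

Let $X$ be an involution-free space with at least two points. Fix an irreducible local factor $B$, with $Y=B\times C\subseteq X$.

For $k\ge1$, put $Y_k=B^k\times C$. Embed it in $X^k$ by
$$(\beta_1,\dots,\beta_k,c)\mapsto((\beta_1,c),\dots,(\beta_k,c)).$$
Let $W_k\subseteq X^k$ be the union of $Y_k$ and the diagonal of $X^k$. Then $W_1=X$, and $|W_k|$ strictly increases with $k$.

An automorphism of $Y_k$ that preserves the $C$-coordinate extends by the identity to $W_k$. Indeed, active relations do not leave $Y_k$, and for inactive $i$ the map keeps each point in its $\theta_i$-class. In particular, $\operatorname{Aut}B$ embeds in $\operatorname{Aut}X$ and has odd order. By Lemma 11, $B$ is linked. Fix a formula $\varphi(x,\bar y,\bar z)$ witnessing this.

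The active relations connect $B$. To see this, delete the inactive atoms from $\varphi$, which does not change $M^B_\varphi$. A chain of remaining atoms must join $x$ to a variable of $\bar y$, since otherwise the matrix would have rank one. Overlapping rows therefore lie in the same component of the active relations.

Replacing $C$ by one of its components under the active relations, we may assume that **the active relations connect $C$, and hence every $Y_k$**.

### 4.1 Automorphisms of $W_k$

We need a fact about products of finite metric spaces, with the sum metric. Call such a metric space *prime* if it has at least two points and is not a product of two smaller ones. Every finite metric space is a product of primes.

*Under an isometry of a product of primes, each output coordinate is a bijective function of one input coordinate, and different outputs use different inputs.*

Here is a proof. Call a subset convex if it contains every point metrically between two of its points. Any point obtained by mixing the coordinates of $x$ and $y$ lies between them, so convex subsets are products of subsets. A line on which only one coordinate varies is convex and prime. Its image is therefore contained in such a line. Thus the isometry is an automorphism of a Cartesian product of complete graphs, and these automorphisms have the stated form [HIK11, Chapter 6].

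For an automorphism $\pi$ of $Y_k$, write $\pi_j$ for its $j$th $B$-coordinate.

**Lemma 12.** *There is a nonconstant map $q:B\to Q$ with the following property. If $\pi\in\operatorname{Aut}W_k$ fixes the diagonal pointwise, then some permutation $\sigma$ of $\{1,\dots,k\}$ satisfies*
$$q(\pi_j(\beta_1,\dots,\beta_k,c))=q(\beta_{\sigma(j)})\tag{4}$$
*for every $j$ and every point of $Y_k$.*

*Proof.* For a space $A$, put $\kappa^A=\big(M^A_\varphi(M^A_\varphi)^{\mathsf T}\big)^{|B|}$. This nonnegative matrix has positive diagonal and is invariant under $\operatorname{Aut}A$. Also $\kappa^{A\times A'}=\kappa^A\otimes\kappa^{A'}$.

Let $\delta^A$ be Hilbert's projective distance between its rows:
$$\delta^A(x,y)=\log\max_{u,v}\frac{\kappa^A(x,u)\,\kappa^A(y,v)}{\kappa^A(y,u)\,\kappa^A(x,v)}.$$
Here the maximum is over the common support if the two rows have the same support. Otherwise the distance is $\infty$. This is an invariant extended pseudometric, and it is additive on products.

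The matrix $\kappa^B$ is positive and has rank greater than one. Hence $\delta^B$ is finite and not identically zero. Identify points at distance zero, and factor the resulting metric space into primes. Let $q:B\to Q$ be the projection to one prime factor.

Now take $\pi$ as in the statement. It restricts to an automorphism of $Y_k$. For $c\in C$, let $C_c$ be the set of points at finite $\delta^C$-distance from $c$. Then $B^k\times C_c$ is a finite-distance class of $Y_k$. It contains diagonal points, so $\pi$ preserves it.

On this class, $q\circ\pi_j$ is a bijective function of one prime input coordinate. At a diagonal point $(\beta,\dots,\beta,c')$ it equals $q(\beta)$. The prime coordinates of $(\beta,c')\in B\times C_c$ vary independently. So the input coordinate must be some $q(\beta_l)$, and the bijection must be the identity. Thus (4) holds on $B^k\times C_c$ for a permutation $\sigma_c$.

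It remains to show that $\sigma_c=\sigma_{c'}$ whenever $c\mathrel{\theta_i}c'$ for an active $i$. Let $\tau=\ker q$, which is tight. After its output coordinates are permuted, the restriction of $\pi$ to $B^k\times C_c$ is a $\tau$-mixer with distinguished input $\beta_{\sigma_c(j)}$ and output $\pi_j$. The same holds for $c'$.

Suppose $l=\sigma_c(j)$ differs from $l'=\sigma_{c'}(j)$. Set $\beta_l=x$ and $\beta_{l'}=y$, and fix the other $B$-coordinates. Let $t(x,y)$ and $t'(x,y)$ be the values of $\pi_j$ at $c$ and $c'$, respectively. Then $t(x,y)\mathrel{\theta_i}t'(x,y)$.

By tightness, $t$ is bijective in $x$, so $(x,y)\mapsto(t(x,y),y)$ is an automorphism of $B^2$. Fix $z\in B$. Inverting this automorphism gives an endomorphism $u$ of $B$ with $t(u(y),y)=z$ for all $y$.

By Lemma 7(2), the map $y\mapsto t'(u(y),y)$ is bijective. But its image lies in the $\theta_i$-class of $z$, which is a proper subset of $B$. This is a contradiction. ∎

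Let $\Gamma_k$ be the group of automorphisms of $W_k$ that fix $W_k\setminus Y_k$ pointwise and preserve each $q(\beta_j)$ on $Y_k$.

**Lemma 13.** *$\Gamma_k$ has odd order.*

*Proof.* We have $\Gamma_1\le\operatorname{Aut}X$. For $k\ge2$, write points of $Y_k$ as $(\beta,w)\in B\times Y_{k-1}$. Let $\mathcal L$ and $\mathcal U$ be the subgroups of $\Gamma_k$ preserving $w$ and $\beta$, respectively.

The group $\mathcal L$ embeds in a power of $\operatorname{Aut}B$. For each $\beta$, the subspace $(\{\beta\}\times Y_{k-1})\cup(W_k\setminus Y_k)$ is a copy of $W_{k-1}$. Restriction to these subspaces embeds $\mathcal U$ in a power of $\Gamma_{k-1}$. By induction, both subgroups have odd order.

Any $\pi\in\Gamma_k$ restricts to a $(\ker q)$-mixer on $B\times Y_{k-1}$. By tightness, $\lambda(\beta,w)=(\pi_1(\beta,w),w)$ is an automorphism of $Y_k$. It extends to an element of $\mathcal L$, and $\pi\lambda^{-1}\in\mathcal U$. Hence $\Gamma_k=\mathcal U\mathcal L$, whose size divides $|\mathcal U||\mathcal L|$. ∎

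### 4.2 Defining an implication

A *pinned gadget* has $n$ roots and, for each $x\in X$, a further distinguished vertex called the pin for $x$. That pin must map to $x$, or to $(x,\dots,x)$ when the target is $W_k$.

Let $f(\bar x)\in\mathbb F_2$ be the parity of the number of such homomorphisms to $X$ with root values $\bar x$. Call the support of $f$ a **definable** relation. By gluing gadgets, definable relations are closed under conjunction, identification of variables and substitution of elements of $X$.

Write a tuple in $Y^n$ as $(\bar\beta,\bar c)$, with $\bar\beta\in B^n$ and $\bar c\in C^n$.

**Lemma 14.** *On $Y^n$, the function $f$ has the form $f(\bar\beta,\bar c)=f_B(\bar\beta)f_C(\bar c)$. The number of pinned homomorphisms to $W_k$ with root values $(\bar\beta^1,\dots,\bar\beta^k,\bar c)$ is congruent modulo 2 to $\prod_{j=1}^kf(\bar\beta^j,\bar c)$.*

*Proof.* Collapse each set $B\times\{c\}$ to a point, obtaining a space $X_0=(X\setminus Y)\cup C$. A map from the gadget $J$ to $W_k$ is a homomorphism exactly when the induced map $p:J\to X_0$ is a homomorphism and each of the $k$ $B$-coordinates respects the active edges inside $p^{-1}(C)$.

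Consider the components of $J$ under its active edges. A homomorphism $p$ maps each of them wholly into $C$ or wholly outside $C$. Let $F(\bar\beta)$ count the admissible assignments of $B$-values to those components that contain a root or the pin of a point of $Y$. It depends on neither $p$ nor $\bar c$. Let $G_p$ count the admissible assignments to the other components inside $p^{-1}(C)$.

The required count in $W_k$ is
$$\prod_{j=1}^kF(\bar\beta^j)\cdot\sum_pG_p^{\,k},$$
where $p$ ranges over the homomorphisms compatible with $\bar c$ and the pins. The case $k=1$ gives the product form. The second assertion follows from $G_p^k\equiv G_p$ and $(\sum_p G_p)^k\equiv\sum_p G_p\pmod2$. ∎

Call tuples $\bar x^j=(\bar\beta^j,\bar c)\in Y^n$, for $1\le j\le k$, *separated* if they have the same $\bar c$ and pairwise distinct tuples $q(\bar\beta^j)$. Let $W_k[\bar x^1,\dots,\bar x^k]$ be $W_k$ with constants for the diagonal points and for the $n$ points $(x^1_l,\dots,x^k_l)$.

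For separated tuples, this structure is involution-free. Indeed, each of its automorphisms must have $\sigma=\mathrm{id}$ in Lemma 12, and so lies in $\Gamma_k$.

**Lemma 15.** *If $\bar x^1,\dots,\bar x^k$ are separated and $k\ge2$, then some definable relation contains $\bar x^1,\dots,\bar x^{k-1}$ but not $\bar x^k$.*

*Proof.* The structures $W_k[\bar x^1,\dots,\bar x^k]$ and $W_{k-1}[\bar x^1,\dots,\bar x^{k-1}]$ are involution-free and have different sizes. By Lemmas 2 and 14, some pinned gadget satisfies $\prod_{j\le k}f(\bar x^j)\ne\prod_{j<k}f(\bar x^j)$. ∎

**Proposition 16.** *There are disjoint sets $O_0,O_1\subseteq X$ of odd size such that $O=O_0\cup O_1$ and*
$$R=(O_0\times O_0)\cup(O_0\times O_1)\cup(O_1\times O_1)$$
*are definable.*

*Proof.* Extend $q$ to $Y$ by $q(\beta,c)=q(\beta)$, and choose separated points $x,y\in Y$. By Lemma 2(3), some quotient of $W_2[x,y]$ has an odd number of homomorphisms to $W_2[x,y]$. Regard this quotient as a pinned gadget. By Lemma 14, the set it defines contains $x$ and $y$. That set lies in $Y$, because active edges connect the root to the pin of a point of $Y$.

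We may therefore choose a minimal definable set $O\subseteq Y$ on which $q$ is nonconstant. By Lemma 14, $O=B'\times C'$.

If $q$ took three values on $O$, then $O$ would contain three separated points, and Lemma 15 would contradict minimality. So $q$ takes two values, which split $O$ into $O_0=B_0\times C'$ and $O_1=B_1\times C'$. Minimality gives:

$(\dagger)$ *Every definable set that meets both $O_0$ and $O_1$ contains $O$.*

*The two parts have odd size.* Put $T=B_0\times B_1\times C'\subseteq W_2$. By $(\dagger)$, for each unary pinned gadget, $f(x)f(y)$ is constant over $(x,y)\in T$. By Lemmas 2 and 14, the structures $W_2[x,y]$ with $(x,y)\in T$ are all isomorphic. The isomorphisms have $\sigma=\mathrm{id}$ in Lemma 12. So $T$ lies in one orbit of the subgroup of $\Gamma_2$ fixing the diagonal pointwise.

This subgroup also preserves $T$: it preserves the $q$-values, and it preserves $f(x)f(y)$ for the gadget defining $O$. Thus $T$ is an orbit of a group of odd order. Hence $|B_0||B_1||C'|$ is odd, and so are $|O_0|$ and $|O_1|$.

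*The relation $R$ is definable.* Choose $a\in O_0$ and $b\in O_1$ with the same $C$-coordinate. Lemma 15 gives a definable relation $R'$ containing $(a,a),(a,b),(b,b)$ but not $(b,a)$. Intersect it with $O^2$.

The rows, columns and diagonal of $R'$ are definable. By $(\dagger)$, row $a$, column $b$ and the diagonal each equal $O$. For $a'\in O_0$, row $a'$ now contains $a'$ and $b$, so it equals $O$. For $b'\in O_1$, column $b'$ contains $a$ and $b'$, so it equals $O$. Hence $R\subseteq R'$.

If $R'$ contained a pair $(b',a')\in O_1\times O_0$, then row $b'$ would equal $O$. Column $a$ would then contain $a$ and $b'$, and so would equal $O$. This would give $(b,a)\in R'$. Hence $R'=R$. ∎

### 4.3 Completing the proof

*Hardness.* Counting modulo 2 the satisfying assignments of a conjunction of implications $u\to v$ is $\oplus\mathrm P$-complete [Fab08, Theorem 3.1].

Given such a formula, attach the gadget for $O$ at each variable and the gadget for $R$ at each implication, sharing the pins. Call the result $J$. Since $|O_0|$ and $|O_1|$ are odd, the number of pinned homomorphisms $J\to X$ has the same parity as the number of satisfying assignments.

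To remove the pins, add the edges of $X$ between them. This does not change the pinned count. The number of unpinned homomorphisms that are injective on the pins is now $|\operatorname{Aut}X|$ times the pinned count, so it has the same parity. Inclusion–exclusion over identifications of pins computes it with a constant number of calls to $\oplus\mathrm{CSP}(X)$.

*Failure of the cube condition.* Suppose $X$ satisfies the condition. Each involution in a reduction of $X^{[3]}$ preserves the diagonal $D_{12}\cap D_{23}\cong X$. Since $X$ is involution-free, each fixes the diagonal pointwise. So the reduction ends at the whole diagonal, and remains valid when the diagonal points are named by constants. Therefore (1) holds for pinned gadgets too.

Apply it to the gadget defining $R$, with $U$ its first root and $V$ its second. It gives
$$\sum_{(x,y)\in R}|\{y':(x,y')\in R\}|\cdot|\{x':(x',y)\in R\}|\equiv|R|\pmod 2.$$
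A term on the left could be odd only if $x\in O_1$ and $y\in O_0$, and no such pair is in $R$. But $|R|$ is a sum of three odd numbers. This contradiction proves Theorem 4. ∎

## 5. The algorithm: proof of Theorem 5

Assume (2). We may assume that $H$ and the input $I$ are nonempty. Put $d=|H|$.

### 5.1 Systems and pseudo-solutions

Call the variables and constraints of $I$ its *sites*. A **system** $A$ assigns a finite set $A_s$ to each site $s$. For each constraint $c$ with scope $(v_1,\dots,v_r)$, it also has maps $A_c\to A_{v_j}$, written $a\mapsto a[j]$. A morphism is a family of maps, one per site, commuting with these. Products and subsystems are taken site by site.

A system is *inhabited* if all its sets are nonempty. It is *relational* if each $a\in A_c$ is determined by $(a[1],\dots,a[r])$. A morphism into a relational system is determined by its components at the variables.

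Let $\mathbf 1$ be the system of singletons. Let $H_I$ be the relational system with the domain of $H$ at each variable and the relation of $c$ at each constraint $c$. Then $\hom(\mathbf1,H_I)=\hom(I,H)$.

More generally, any system $K$ defines an instance $\widehat K$ of $H$. Its variables are the elements of the sets $K_v$, and its constraints are the elements of the sets $K_c$. We have $\operatorname{Hom}(K,H_I)=\operatorname{Hom}(\widehat K,H)$.

Let $\Sigma$ be the symmetric group on $d!$ points. For a finite set $S$, let $F(S)$ be the group of words in the letters of $S$ and their inverses. Two words are identified if they have the same value under every substitution $S\to\Sigma$. This group is finite, being a subgroup of $\Sigma^{\Sigma^S}$. A map $S\to S'$ induces a homomorphism $F(S)\to F(S')$.

A **pseudo-solution** of $A$ is a family $\lambda_s\in F(A_s)$ such that each map $A_c\to A_{v_j}$ sends $\lambda_c$ to $\lambda_{v_j}$. It *supports* $a\in A_s$ if $\lambda_s$ is the one-letter word $a$. We use two levels of consistency.

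- $A$ is **consistent** if it is inhabited and each element is supported by some pseudo-solution.
- $A$ is **stable** if it is inhabited and, for each site $s$ and each $a\in A_s$, it has a consistent subsystem $K$ with $K_s=\{a\}$.

The system $\mathbf1$ is stable.

**Lemma 17.**

1. *The image of a consistent system under a morphism is consistent. The image of a stable system is stable.*
2. *Finite products of consistent systems are consistent.*
3. *Let $K$ be consistent, and let $M$ be relational with $|M_v|\le d!$ for all variables $v$. Suppose permutations $g_k\in\operatorname{Sym}(M_v)$ are given for all $v$ and all $k\in K_v$. Suppose also that $(g_{k[1]},\dots,g_{k[r]})$ preserves $M_c$ for all $c$ and all $k\in K_c$. Then each $g_k$ is a component of an automorphism of $M$.*

*Proof.* Morphisms carry pseudo-solutions to pseudo-solutions and letters to letters. This proves part 1.

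For part 2, given $w\in F(S)$ and $w'\in F(S')$, define $w\otimes w'\in F(S\times S')$ as follows. Replace each letter $a$ of $w$ by a copy of $w'$ in which each letter $a'$ is renamed $(a,a')$. This operation is well defined, commutes with maps of $S$ and $S'$, and sends the letters $a,a'$ to the letter $(a,a')$. So it turns pseudo-solutions supporting $a$ and $a'$ at one site into a pseudo-solution supporting $(a,a')$.

For part 3, take a pseudo-solution $\lambda$ supporting the given $k$. Evaluate each $\lambda_v$ under the substitution $k'\mapsto g_{k'}$. This gives a well-defined $g_v\in\operatorname{Sym}(M_v)$, because $\operatorname{Sym}(M_v)$ embeds in $\Sigma$. The word $\lambda_c$ expresses $(g_{v_1},\dots,g_{v_r})$ as a product of tuples preserving $M_c$ and their inverses. So $(g_v)_v$ is an automorphism, and its component at the site of $k$ is $g_k$. ∎

### 5.2 The algorithm and its running time

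Start with $A=H_I$. Apply the following rules, in any order, until neither applies.

1. If $a\in A_s$ and no consistent subsystem $K\subseteq A$ has $K_s=\{a\}$, delete $a$ and all elements mapping to it.
2. If $A$ has an involution, replace $A$ by its subsystem of fixed points.

Output 1 if the final system is inhabited, and 0 otherwise.

Each application removes an element, so there are linearly many applications. To implement them, we use the following result [FV98, BD06]. *For a fixed finite group $G$, one can decide in polynomial time the satisfiability of constraints of bounded arity that are cosets of subgroups of powers of $G$.* Singletons are cosets, so one can also find a solution by fixing variables in turn.

The groups $F(A_s)$ and $\operatorname{Sym}(A_v)$ have bounded order, so they embed in one fixed finite group. The compatibility conditions on a pseudo-solution are graphs of group homomorphisms. We can therefore test in polynomial time whether an element is supported.

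For rule 1, restrict a copy of $A$ to $\{a\}$ at site $s$, and repeatedly delete unsupported elements. No element of a consistent subsystem of this restriction is ever deleted. So the required $K$ exists exactly when the result is inhabited.

For rule 2, the automorphisms of $A$ are the families $g_v\in\operatorname{Sym}(A_v)$ preserving every $A_c$. These are subgroup constraints. For each $v$ and each permutation of $A_v$ of order 2, search for an automorphism with that component. Some search succeeds if $A$ has an involution. Any automorphism found has even order dividing $d!$, so a power of it is an involution.

Thus the algorithm runs in polynomial time.

### 5.3 Correctness

Let $N$ be the final system. For every stable system $K$,
$$\hom(K,N)\equiv\hom(K,H_I)\pmod2.\tag{5}$$
Indeed, Lemma 17(1) shows that rule 1 deletes nothing in the image of a morphism from $K$. Rule 2 preserves parity by the pairing argument of Lemma 2.

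Take $K=\mathbf1$ in (5). The output is correct if $N$ is not inhabited, and also if $N\cong\mathbf1$. Suppose, for a contradiction, that neither holds. Then $N$ is stable and $|\operatorname{Aut}N|$ is odd. Since $N$ is relational, $|N_v|\ge2$ for some variable $v$.

**Step 1: $N$ has an odd number of injective morphisms to $H_I$.**

Inclusion–exclusion expresses the number of morphisms from $N$ that are injective at every variable as a signed sum of morphism counts from quotients of $N$. These quotients are stable. By (5), the number of injective morphisms $N\to H_I$ therefore has the parity of $|\operatorname{Aut}N|$, which is odd.

Define a relational system $M$ as follows. Let $M_v$ be the set of injections from $N_v$ to the domain of $H$, so that $|M_v|\le d!$. Let $M_c$ consist of the tuples of injections that carry $N_c$ into the relation of $c$. We have just shown that $\hom(\mathbf1,M)$ is odd.

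Reduce $M$ by involutions to an involution-free system $M^*$. It is inhabited, because $\hom(\mathbf1,M^*)$ is odd.

**Step 2: there is an inhabited system $K'$ with $\hom(K',M)$ odd, and with morphisms $p_1,\dots,p_m:K'\to N$ such that**
$$\{p_1(k),\dots,p_m(k)\}=N_s\qquad\text{for every site }s\text{ and every }k\in K'_s.\tag{6}$$

For each site $s$ and each $a\in N_s$, choose a consistent subsystem of $N$ whose set at $s$ is $\{a\}$. Let $K$ be the product of all these subsystems. It is consistent, and its projections satisfy (6). It is used only in this proof, so its size is immaterial.

Consider the morphisms $K\times M^*\to M^*$ that are injective on every set $\{k\}\times M^*_v$ with $k\in K_v$. They are exactly the families $(g_k)$ of Lemma 17(3), and they form a group under componentwise composition. By that lemma, every $g_k$ has odd order. Hence this group has odd order.

Apply inclusion–exclusion to these injectivity conditions. It gives a quotient $K'$ of $K\times M^*$ for which $\hom(K',M^*)$ is odd, and which identifies only elements with the same $K$-coordinate. Then $\hom(K',M)$ is odd too. The system $K'$ is inhabited and has a morphism to $K$. Composing it with the projections of $K$ gives (6).

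**Step 3: $\hom(K',M)$ is even.**

A morphism $K'\to M$ assigns an injection $\psi_k$ from $N_v$ to the domain of $H$ to each $k\in K'_v$. Define $h_j(k)=\psi_k(p_j(k))$. Then $h_1,\dots,h_m\in X_{\widehat{K'}}$, and
$$h_j(k)=h_l(k)\iff p_j(k)=p_l(k)\tag{7}$$
for all $j,l$ and every variable $k$ of $\widehat{K'}$.

Conversely, take any $h_1,\dots,h_m\in X_{\widehat{K'}}$ satisfying (7). By (6) at the variables, they determine injections $\psi_k$. By (6) at the constraints, these injections carry every tuple of $N_c$ into the relation of $c$. So $\hom(K',M)$ is exactly the number of tuples satisfying (7).

Condition (7) consists of equalities and some number $t$ of disequalities. We have $t\ge1$, by (6) and because $|N_v|\ge2$ for some $v$. Inclusion–exclusion over the disequalities writes the count as a signed sum of $2^t$ terms, each imposing only equalities.

Each term is $\hom(J,X_{\widehat{K'}})$ for a structure $J$ on $\{1,\dots,m\}$. By (2), all the terms have the same parity. Their signed sum is therefore even.

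Steps 2 and 3 contradict each other. This proves Theorem 5, and completes the proof of Theorem 1. ∎

## 6. What remains open

Theorem 1 concerns the modulus 2 only. Proposition 10 involves no modulus, but Lemma 14 and the passage to identity (2) use that 1 is the only nonzero residue. For odd primes, summing out variables produces nontrivial weights in $\mathbb F_p$. We do not classify general structures for odd primes or for higher powers of 2.
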